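\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\per}{\operatorname{per}}
\newcommand{\TV}{d_{\mathrm{TV}}}

\title{Permanental polynomials of random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a uniformly random $n\times n$ matrix over a fixed finite field of odd characteristic. We prove that $\per(tI-A)$ is close in total variation to a uniformly random monic polynomial of degree $n$, and that $\per(A)$ is asymptotically independent of the similarity class of $A$. For integer matrices with independent entries from a fixed, sufficiently long interval, we show that $\per(tI-A)$ is irreducible with high probability, with Galois group containing the alternating group. For random sign matrices, we show that with high probability all of its irreducible factors have degree linear in $n$.
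\end{abstract}

\maketitle

\section{Introduction}

An $n\times n$ matrix $A$ has a \emph{characteristic polynomial} and a \emph{permanental polynomial},
\[
\chi_A(t)=\det(tI-A)\qquad\text{and}\qquad \Phi_A(t)=\per(tI-A),
\]
where the permanent of a matrix $(b_{i,j})$ is $\sum_{\sigma\in S_n}\prod_i b_{i,\sigma(i)}$. Both are monic of degree $n$. When $A$ is uniformly random over a finite field, the law of $\chi_A$ is given by a formula of Reiner~\cite{Rei61}.

\begin{fact}\label{fact:reiner}
Let $F(u,m)=\prod_{j=1}^m(1-u^{-j})$, and let $A\in\F_q^{n\times n}$ be uniformly random. If $f=\prod_i\pi_i^{e_i}$ has degree $n$, where the $\pi_i$ are distinct monic irreducible polynomials, then
\[
\Pr[\chi_A=f]=q^{-n}\,\frac{F(q,n)}{\prod_iF(q^{\deg\pi_i},e_i)}.
\]
\end{fact}

This law stays far from uniform as $n\to\infty$. For instance, linear dependences between the rows make the constant term vanish with limiting probability $1-\prod_{j\ge1}(1-q^{-j})>1/q$.

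In characteristic $2$ we have $\Phi_A=\chi_A$. In odd characteristic, even the constant term $(-1)^n\per(A)$ of $\Phi_A$ was understood only recently. Ghasemi, Gross and Kopparty~\cite{GGK25} conjectured that it is asymptotically uniform. Hunter, Kwan and Sauermann~\cite{HKS26} showed that in the limit it vanishes less often than the determinant. The conjecture was then proved by Sun, Yang and Zeng~\cite{SYZ26}, with error $O(\log n/n)$. Our first result says that all $n$ non-leading coefficients of $\Phi_A$ are \emph{jointly} asymptotically uniform. We write $\TV$ for total variation distance.

\begin{theorem}\label{thm:poly}
For each odd prime power $q$ there is $c>0$ such that the following holds. Let $A\in\F_q^{n\times n}$ be uniformly random, and let $U_n\in\F_q[t]$ be a uniformly random monic polynomial of degree $n$. Then
\[
\TV(\Phi_A,U_n)=O_q(n^{-c}).
\]
\end{theorem}

Thus every limit law for random polynomials over $\F_q$ holds for $\Phi_A$. For example, $\Phi_A$ is squarefree with probability $1-1/q+o(1)$, and the degrees of its irreducible factors, divided by $n$, have the Poisson--Dirichlet limit.

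The reason offered in \cite{HKS26} for expecting uniformity is that the permanent appears to have no interpretation in linear algebra. Our second result makes this precise for random matrices. Let $[A]$ be the similarity class of $A$. It determines every basis-independent property of $A$, including its rank, determinant, eigenvalues and Jordan form.

\begin{theorem}\label{thm:similar}
For each odd prime power $q$ there is $c>0$ such that the following holds. Let $A\in\F_q^{n\times n}$ and $U\in\F_q$ be uniformly random and independent. Then
\[
\TV\big((\per(A),[A]),\,(U,[A])\big)=O_q(n^{-c}).
\]
\end{theorem}

So no similarity invariant agrees with the permanent on more than a $1/q+o(1)$ fraction of matrices. Also, the permanent is asymptotically uniform on every conjugation-invariant set whose density is bounded away from zero, such as $\mathrm{SL}_n(\F_q)$ or the set of singular matrices.

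\subsection{General distributions}
Theorem~\ref{thm:poly} survives small changes to the law of the entries. A weaker form holds for all non-degenerate laws.

\begin{theorem}\label{thm:general}
Fix an odd prime power $q$ and a distribution $\mu$ on $\F_q$, and let $A\in\F_q^{n\times n}$ have independent entries with law $\mu$.
\begin{enumerate}[(a)]
\item There is $\eta_q>0$ such that if $\mu(z)\ge(1-\eta_q)/q$ for all $z$, then $\TV(\Phi_A,U_n)=O(n^{-c})$ for some $c>0$.
\item If $\mu$ is not supported on a coset of a proper additive subgroup, then there is $c>0$ such that, for every monic $D\in\F_q[t]$ with $\deg D\le cn$, the residue $\Phi_A\bmod D$ is within total variation distance $O(e^{-cn})$ of uniform.
\end{enumerate}
\end{theorem}

Working modulo several primes at once, we obtain information about the factorisation of $\Phi_A$ over $\Q$.

\begin{theorem}\label{thm:integers}
Fix a finitely supported distribution $\mu$ on $\Z$ which is not a point mass, and let $A\in\Z^{n\times n}$ have independent entries with law $\mu$.
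\begin{enumerate}[(a)]
\item There is $\theta>0$, depending only on $\mu$, such that with probability $1-o(1)$ every irreducible factor of $\Phi_A$ has degree greater than $\theta n$.
\item If $\mu$ is uniform on $H\ge2$ consecutive integers, then $\liminf_{n\to\infty}\Pr[\Phi_A\text{ is irreducible}]>0$.
\item There is an absolute constant $H_0$ such that if $\mu$ is uniform on $H\ge H_0$ consecutive integers, then with probability $1-o(1)$ the polynomial $\Phi_A$ is irreducible and its Galois group contains the alternating group of degree $n$.
\end{enumerate}
\end{theorem}

For polynomials with independent coefficients, results of this kind are due to Bary-Soroker and Kozma~\cite{BK20} and to Bary-Soroker, Koukoulopoulos and Kozma~\cite{BKK23}. Irreducibility of $\chi_A$ was conjectured by Babai and by Vu and Wood (see \cite{Vu21}). Eberhard~\cite{Ebe22} proved it when $\mu$ is uniform modulo a product of four distinct primes, and for every $\mu$ as above under the extended Riemann hypothesis. Theorem~\ref{thm:integers} is unconditional. The earlier work on random permanental polynomials that we know of concerns their moments and complex zeros (see e.g.\ \cite{Fyo06,FY26}).

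\begin{remark}
For random sign matrices, Theorem~\ref{thm:integers}(a) shows that $\Phi_A$ typically has a bounded number of irreducible factors. We are not able to show that this number is $1$. We also do not know whether the conclusion of Theorem~\ref{thm:general}(a) holds under the hypothesis of (b), or whether the Galois group in Theorem~\ref{thm:integers}(c) is typically all of $S_n$.
\end{remark}

\subsection{Overview of the paper and proofs}
In Section~\ref{sec:uniform} we prove Theorems~\ref{thm:poly} and~\ref{thm:similar}. There are fewer than $q^k$ linear combinations of the coefficients of $\Phi_A$ which have degree $k$ in the entries of $A$. We show that each is at most as biased as a $k\times k$ permanent. To conclude by Parseval's identity, we need this bias to be $O(\beta^k)$ for some $\beta<q^{-1/2}$. A bound tending to zero is not enough, and neither is an exponential bound with a worse rate.

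We obtain this bound by playing two recursions against each other. The first exposes a column, and passes from nearly square matrices to wider ones. It is closely related to the recursion of Sun, Yang and Zeng~\cite{SYZ26}, which uses the same square-zero algebra and the same quadratic form, but loses an additive term of order $1/n$ at each step. We avoid that loss by erasing exposed entries. The second recursion exposes a row, and handles wide matrices. Our erasing inequalities are elementary relatives of Lovett's monotonicity of analytic rank~\cite{Lov19} and of the Gaussian compression argument of Koehler and Leung~\cite{KL26}. The idea of comparing a random row with a lazier one is familiar from Kahn, Koml\'os and Szemer\'edi~\cite{KKS95}.

In Section~\ref{sec:general} we prove Theorems~\ref{thm:general} and~\ref{thm:integers}. The passage from finite fields to $\Q$ follows the strategy of \cite{BK20,BKK23}: a divisor of degree $k$ over $\Z$ gives a divisor of degree $k$ modulo every prime, and this is unlikely to happen for many primes at once.

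\section{Proofs for the uniform case}\label{sec:uniform}

Throughout this section, $q$ is a fixed odd prime power and $\psi$ is a nontrivial additive character of $\F_q$. Implicit constants may depend on $q$ and on the parameter $\eta$ below. We write
\[
\Phi_A(t)=t^n+\sum_{k=1}^n(-1)^kc_k(A)\,t^{n-k},
\]
so that $c_k(A)$ is the sum of the permanents of the principal $k\times k$ submatrices of $A$. By the Cauchy--Schwarz inequality and Parseval's identity, any random vectors $Y,Y'\in\F_q^d$ satisfy
\begin{equation}\label{eq:parseval}
\TV(Y,Y')\le\Big(\sum_{\lambda\in\F_q^d}\big|\E\psi(\lambda\cdot Y)-\E\psi(\lambda\cdot Y')\big|^2\Big)^{1/2}.
\end{equation}

With Section~\ref{sec:general} in mind, we state our main estimate for a family of laws that includes the uniform one.

\begin{definition}
Let $0\le\eta<1$. A random element of $\F_q$ is \emph{$\eta$-lazy} if it is forced to be $0$ with probability $\eta$, and is uniform otherwise. A random vector or matrix is $\eta$-lazy if its entries are independent and $\eta$-lazy.
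\end{definition}

The law of an $\eta$-lazy element $x$ is invariant under multiplication by nonzero scalars, and $\E\psi(\xi x)=\eta$ for all $\xi\ne0$.

\begin{proposition}\label{prop:bias}
For each $0\le\eta<1$ there is $\beta=\beta(q,\eta)\in(1/q,1)$ such that an $\eta$-lazy $k\times k$ matrix $X$ satisfies
\[
0\le\E\psi(\per(X))=O(\beta^k).
\]
Moreover, there is $\eta_q\in(0,1/2]$ such that we can take $\beta<q^{-1/2}$ whenever $\eta\le\eta_q$.
\end{proposition}

Proposition~\ref{prop:bias} is proved in Section~\ref{sec:bias}. We apply it through the next lemma, which discards lower-order terms. If a polynomial in the entries of vectors $r_1,\dots,r_k$ has degree at most $1$ in each vector, its \emph{multilinear part} is the sum of the terms that involve all $k$ vectors.

\begin{lemma}\label{lem:dominate}
Let $R$ be a finite field or $\Z$, and let $\varphi$ be an additive character of $R$. Let $G$ be a polynomial over $R$ of degree at most $1$ in each of $k$ vectors, with multilinear part $T$. Let $r_1,\dots,r_k,r_1',\dots,r_k'$ be independent random vectors such that $|\E\varphi(\xi\cdot r_i)|\le\E\varphi(\xi\cdot r_i')$ for all $i$ and all vectors $\xi$ over $R$. Then
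\[
|\E\varphi(G(r_1,\dots,r_k))|\le\E\varphi(T(r_1',\dots,r_k')).
\]
\end{lemma}

\begin{proof}
Write $G=\xi\cdot r_1+G_0$, where $\xi$ and $G_0$ depend only on $r_2,\dots,r_k$. Averaging first over $r_1$ gives $|\E\varphi(G)|\le\E\varphi(\xi\cdot r_1')$. In other words, we may delete the terms not involving $r_1$ and replace $r_1$ by $r_1'$. Now do the same with $r_2,\dots,r_k$ in turn.
\end{proof}

\begin{fact}\label{fact:corner}
Consider $\lambda_1c_1(A)+\dots+\lambda_kc_k(A)$ as a polynomial in the rows of the top-left $k\times k$ submatrix $A'$ of $A$, with all other entries fixed. It has degree at most $1$ in each row, and its multilinear part is $\lambda_k\per(A')$.
\end{fact}

Indeed, a principal submatrix of size at most $k$ which meets every row of $A'$ must be $A'$ itself.

We now prove a robust version of Theorem~\ref{thm:poly}. For a set of positions $\Omega\subseteq\{1,\dots,n\}^2$ and a matrix $B\in\F_q^{n\times n}$, let $A_{\Omega,B}$ be the random matrix which has independent uniform entries in $\Omega$ and agrees with $B$ elsewhere. Put
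\[
\Delta_q(\Omega)=\max_B\TV(\Phi_{A_{\Omega,B}},U_n).
\]
Theorem~\ref{thm:poly} is the case $\eta=0$ of the following statement.

\begin{proposition}\label{prop:robust}
Let $0\le\eta\le\eta_q$, and let $\Omega$ contain each position independently with probability $1-\eta$. Then $\E\Delta_q(\Omega)=O(n^{-c})$ for some $c>0$.
\end{proposition}

\begin{proof}
Let $b_k(\Omega)$ be the maximum of $|\E\psi(G(A_{\Omega,B}))|$ over all $B$ and all $G=\lambda_1c_1+\dots+\lambda_kc_k$ with $\lambda_k\ne0$. There are at most $q^k$ such $G$, so \eqref{eq:parseval} gives
\begin{equation}\label{eq:levels}
\Delta_q(\Omega)\le\sum_{k=1}^nq^{k/2}b_k(\Omega).
\end{equation}
We bound $\E b_k(\Omega)$ in two ways.

For the first bound, let $X$ be the $k\times k$ matrix which has independent uniform entries in $\Omega\cap\{1,\dots,k\}^2$ and zeros elsewhere. Condition on the entries of $A_{\Omega,B}$ outside its top-left $k\times k$ submatrix, and apply Fact~\ref{fact:corner} and Lemma~\ref{lem:dominate}. Since $\lambda_k$ can be absorbed into a row of $X$, we get $b_k(\Omega)\le\E[\psi(\per(X))\mid\Omega]$. When $\Omega$ is random, $X$ is $\eta$-lazy. Hence
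\begin{equation}\label{eq:large-k}
\E b_k(\Omega)=O(\beta^k),\qquad\text{where }\beta<q^{-1/2}.
\end{equation}

The second bound is for small $k$. Regard positions as arcs of a directed graph with loops, and fix $\lfloor n/k\rfloor$ vertex-disjoint directed cycles of length $k$. Let $M$ be the number of these cycles that lie in $\Omega$. Condition on all entries outside those $M$ cycles, and let $z_j\in\F_q^M$ list the entries on their $j$th arcs. Then
\[
G=\lambda_k\sum_{i=1}^Mz_{1,i}\cdots z_{k,i}+(\text{terms of degree less than }k),
\]
because a permutation of $k$ vertices that uses only arcs of the chosen cycles is one of the cycles. Apply the Cauchy--Schwarz inequality once for each of $z_1,\dots,z_k$, introducing independent copies $z_1',\dots,z_k'$. Each term of degree less than $k$ misses some $z_j$, and so cancels. We obtain
\[
|\E\psi(G)|^{2^k}\le\E\psi\Big(\lambda_k\sum_{i=1}^M\prod_{j=1}^k(z_{j,i}-z'_{j,i})\Big)=\big(1-(1-1/q)^{k-1}\big)^M.
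\]
As $q\ge3$, it follows that $b_k(\Omega)\le\exp(-3^{-k}M)$. Now $M$ is binomial, with at least $n/(2k)$ trials and success probability $(1-\eta)^k\ge2^{-k}$. Using $1-e^{-x}\ge x/2$ for $0\le x\le1$, we get
\begin{equation}\label{eq:small-k}
\E b_k(\Omega)\le\exp\Big(-\frac{n}{4k\,6^k}\Big).
\end{equation}
For large $n$ and $k\le(\log n)/4$, this is at most $e^{-\sqrt n}$. To finish, take expectations in \eqref{eq:levels}, using \eqref{eq:small-k} for $k\le(\log n)/4$ and \eqref{eq:large-k} for all larger $k$.
\end{proof}

\subsection{Independence from the similarity class}

We first show that the permanent is uncorrelated with every linear combination of minors. (By a minor we always mean a determinant.)

\begin{lemma}\label{lem:minors}
Let $A\in\F_q^{n\times n}$ be uniformly random, let $\lambda\ne0$, and let $L(A)$ be any linear combination of minors of $A$, of any sizes. Then $|\E\psi(\lambda\per(A)+L(A))|=O(\beta^n)$, where $\beta=\beta(q,0)<q^{-1/2}$.
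\end{lemma}

\begin{proof}
We may assume $n\ge3$. As a polynomial in the rows, $\lambda\per+L$ has multilinear part $\lambda\per+\lambda'\det$ for some $\lambda'$. Apply Lemma~\ref{lem:dominate}, with each $r_i'$ uniform among the vectors whose first two coordinates are equal. The $r_i'$ are the rows of a matrix $(y\;\,y\;\,B)$, where $y\in\F_q^n$ and $B\in\F_q^{n\times(n-2)}$ are uniform and independent. Its determinant is zero. So it suffices to bound $\E\psi(\lambda\per(y\;\,y\;\,B))$.

The vector $y$ has fewer than two nonzero entries with probability at most $nq^{1-n}=O(\beta^n)$. Otherwise, fix $y$, choose $a\ne b$ with $y_ay_b\ne0$, and condition on rows $a$ and $b$ of $B$. Let $B'$ consist of the other rows of $B$. As a polynomial in these rows, $\per(y\;\,y\;\,B)$ has multilinear part $2y_ay_b\per(B')$. Since $q$ is odd, Lemma~\ref{lem:dominate} and Proposition~\ref{prop:bias} give the bound $O(\beta^{n-2})$.
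\end{proof}

Next we show that $[A]$ can usually be read off from $n+o(n)$ linear combinations of minors. The \emph{repeated part} of a monic polynomial $\prod_i\pi_i^{e_i}$ is the product of the $\pi_i^{e_i}$ with $e_i\ge2$. If it has degree greater than $d$, then it is divisible by $g^2$ for some monic $g$ of degree greater than $d/3$. A union bound over $g$ gives
\begin{equation}\label{eq:repeated}
\Pr[\text{the repeated part of }U_n\text{ has degree greater than }d]=O(q^{-d/3}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:similar}]
Assume that $n$ is large, and let $K=\lfloor(\log_2n)/8\rfloor$. Call a minor of $tI-A$ \emph{special} if it uses all of the first $n-K$ rows and all of the first $n-K$ columns. There are at most $4^K\le n^{1/4}$ special minors. For each monic $Q$ of degree at most $\sqrt n$, let $S_Q$ list the coefficients of $\chi_A$ and the coefficients of the residues modulo $Q$ of all special minors. This is a list of $n+O(n^{3/4})$ linear combinations of minors of $A$ (including the empty minor). By \eqref{eq:parseval} and Lemma~\ref{lem:minors},
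\begin{equation}\label{eq:SQ}
\sum_Q\TV\big((\per(A),S_Q),(U,S_Q)\big)\le q^{n/2+o(n)}\beta^n,
\end{equation}
which is exponentially small.

Let $Q_A$ be the repeated part of $\chi_A$. Let $\mathcal G$ be the event that
\begin{enumerate}[(i)]
\item $\deg Q_A\le\sqrt n$, and
\item for every irreducible $\pi$, the first $n-K$ rows of $tI-A$ are linearly independent modulo $\pi$, and so are the first $n-K$ columns.
\end{enumerate}

We claim that $\Pr[\mathcal G^{\mathrm c}]=O(q^{-K})$. For $u\ge3$ we have $F(u,m)\ge1-1/(u-1)\ge e^{-3/u}$. There are at most $q^d/d$ monic irreducibles of degree $d$, so Fact~\ref{fact:reiner} gives $\Pr[\chi_A=f]=O(n^3q^{-n})$ for all $f$. By \eqref{eq:repeated}, (i) fails with probability $O(n^3q^{-\sqrt n/3})$.

For (ii), write the first $n-K$ rows of $A$ as $(A_1\;A_2)$, with $A_1$ square. A dependence modulo $\pi$ gives a left eigenvector $v$ of $A_1$, over an extension field, with $vA_2=0$. So the linear system
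\[
vA_1^jA_2=0\qquad(j\ge0)
\]
has a nonzero solution over an extension field, and hence over $\F_q$. Fix a nonzero $v\in\F_q^{n-K}$. Revealing $vA_1,vA_1^2,\dots$ one at a time shows that $v,vA_1,\dots$ span a space of dimension $d$ with probability at most $q^{d-(n-K)}$. In that case $A_2$ annihilates this space with probability $q^{-dK}$. Summing over $v$ and $d\ge1$ gives $O(q^{-K})$. Columns are treated in the same way, which proves the claim.

Let $Y=(Q_A,S_{Q_A})$ if (i) holds, and let $Y$ be a dummy symbol otherwise. On $\mathcal G$, the class $[A]$ is a function of $Y$. Indeed, $[A]$ is determined by $\chi_A$ together with the Smith form of $tI-A$ over the local ring at each repeated factor $\pi$ of $\chi_A$. Suppose that $\pi$ has multiplicity $e$, and that $tI-A$ has rank $r$ modulo $\pi$. By (ii), modulo $\pi$ we can extend the first $n-K$ rows to a row basis, and likewise for columns. A row basis and a column basis meet in an invertible submatrix. So the largest special minors that are nonzero modulo $\pi$ have size $r$. Pick one, and form the Schur complement of the corresponding submatrix. Up to sign, its entries are special minors divided by the chosen one, so $Y$ determines them modulo $\pi^e$. This determines the local Smith form, since all its diagonal entries divide $\pi^e$.

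Finally, each $S_Q$ determines whether $Q_A=Q$. Hence $\TV((\per(A),Y),(U,Y))$ is at most the sum in \eqref{eq:SQ} plus $\Pr[\mathcal G^{\mathrm c}]$. Passing from $Y$ to $[A]$ costs at most a further $2\Pr[\mathcal G^{\mathrm c}]$. As $q^{-K}=O(n^{-1/8})$, the theorem follows.
\end{proof}

\subsection{The bias of the permanent}\label{sec:bias}

We now prove Proposition~\ref{prop:bias}. Fix $\eta$, and say ``lazy'' for ``$\eta$-lazy''. Let $\rho=\eta+(1-\eta)/q$. This is the probability that a lazy element is zero, and is its largest point probability.

Let $R_n=\F_q[x_1,\dots,x_n]/(x_1^2,\dots,x_n^2)$, write $x_S=\prod_{i\in S}x_i$, and identify a vector $u\in\F_q^n$ with $\sum_iu_ix_i\in R_n$. In the product of the rows of an $m\times n$ matrix, the coefficient of $x_S$ (for $|S|=m$) is the permanent of the submatrix with column set $S$. For $m\le n$, call an $m\times n$ matrix \emph{degenerate} if all these permanents vanish. Let $\gamma(m,n)$ be the probability that a lazy $m\times n$ matrix is degenerate, with $\gamma(0,n)=0$.

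\begin{lemma}\label{lem:erase}
\begin{enumerate}[(a)]
\item If $y$ is a lazy vector and $L$ is a linear map, then $\Pr[Ly=z]\le\Pr[Ly=0]$ for all $z$.
\item Consider a matrix in which one row (or one column) is fixed and the rest is lazy. Replacing any of the fixed entries by zeros does not decrease the probability that a given collection of square submatrices all have permanent zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Given the set of coordinates forced to be zero, $y$ is uniform on a subspace, and hence so is $Ly$. This proves (a). For (b), suppose that a row is fixed, and erase its entries one at a time. To erase the entry in column $j$, condition on all other columns. Each of the permanents is then either constant or a linear form in column $j$, so (a) applies to the lazy part of that column.
\end{proof}

We start from the following crude estimates. The first is essentially the row-by-row bound of \cite{HKS25,HKS26}.

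\begin{lemma}\label{lem:crude}
For $1\le m\le n$ we have $\gamma(m,n)=O(\rho^{n-m})$. Also, the probability that all $(m-1)\times(m-1)$ submatrices of a lazy $m\times n$ matrix have permanent zero is $O(\rho^{2(n-m)})$.
\end{lemma}

\begin{proof}
Let $f\in R_n$ be nonzero and homogeneous of degree $d$, and let $x_S$ appear in $f$. Let $u$ be lazy, and condition on $(u_i)_{i\in S}$. For each $a\notin S$, the coefficient of $x_Sx_a$ in $fu$ is a nonconstant affine function of $u_a$ alone. Hence $\Pr[fu=0]\le\rho^{n-d}$.

Now go through the rows in order, and keep a row if its product with the rows already kept is nonzero. Whatever has happened before, row $i$ is discarded with probability at most $\rho^{n-i+1}$. These numbers have sum $O(\rho^{n-m})$. The first event in the lemma requires a discarded row, and the second requires two.
\end{proof}

For wide matrices, we show that degeneracy is not much more likely than a zero row. A sharper estimate for uniform entries and $m\le0.1\sqrt n$ was proved in \cite{GGK25}.

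\begin{lemma}\label{lem:wide}
For $m\le n/2$ we have $\gamma(m,n)=O(n^3\rho^n)$.
\end{lemma}

\begin{proof}
We show that whenever $3\le m\le n-2$,
\begin{equation}\label{eq:row}
\gamma(m,n)\le\rho\,\gamma(m-1,n-1)+O\big(n^2\rho^n+\rho^{2(n-m)}\big).
\end{equation}
The lemma follows by iterating \eqref{eq:row} until at most two rows remain, and then using Lemma~\ref{lem:crude}.

Expose the first row. It has fewer than three nonzero entries with probability $O(n^2\rho^n)$. Otherwise, by Lemma~\ref{lem:erase}(b), and after permuting and rescaling columns, we may suppose that it is $(1,1,1,0,\dots,0)$. Write the remaining rows as $(y_1\;y_2\;y_3\;B)$, where $B$ is $(m-1)\times(n-3)$. View the \emph{columns} of this matrix as elements of $R_{m-1}$, and let $V_j$ be the span of all products of $j$ distinct columns of $B$. Expanding along the first row, we see that degeneracy means
\[
V_{m-1}=0,\qquad (y_i+y_j)V_{m-2}=0\ \text{ for all }i\ne j,\qquad (y_1y_2+y_1y_3+y_2y_3)V_{m-3}=0.
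\]
Since $q$ is odd, the second condition says that $y_1,y_2,y_3$ all lie in the subspace $W=\{y\in\F_q^{m-1}:yV_{m-2}=0\}$.

Fix $B$. For fixed $y_1$ and $y_3$, the conditions on $y_2$ form an inhomogeneous linear system. By Lemma~\ref{lem:erase}(a), deleting the term $y_1y_3$ does not decrease the probability. Then, viewing the new conditions as a system in $y_1$, we may also delete $y_2y_3$. We are left with the condition $y_3\in W$, together with
\[
V_{m-1}=0,\qquad y_1V_{m-2}=y_2V_{m-2}=0,\qquad y_1y_2V_{m-3}=0.
\]
The displayed conditions say exactly that the lazy $(m-1)\times(n-1)$ matrix $(y_1\;y_2\;B)$ is degenerate. If $V_{m-2}\ne0$, then $W$ is a proper subspace, so $\Pr[y_3\in W\mid B]\le\rho$. By Lemma~\ref{lem:crude} we have $\Pr[V_{m-2}=0]=O(\rho^{2(n-m)})$. This proves \eqref{eq:row}.
\end{proof}

The next recursion leads from nearly square matrices to wide ones. For $s\ge1$, let
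\[
\kappa_s=\min\{2\rho-\rho^2,\ (s+2)\rho^s\}.
\]

\begin{lemma}\label{lem:column}
For $2\le m\le n-1$ and $s=n-m$ we have
\[
\gamma(m,n)\le\kappa_s\,\gamma(m-1,n-1)+\gamma(m-2,n-1)+O(n\rho^n).
\]
\end{lemma}

\begin{proof}
Expose the last column. By Lemma~\ref{lem:crude}, the outcomes with at most one nonzero entry contribute at most
\[
\rho^m\gamma(m,n-1)+m\rho^{m-1}\gamma(m-1,n-1)=O(n\rho^n).
\]
Otherwise, by Lemma~\ref{lem:erase}(b), and after permuting and rescaling rows, we may suppose that this column is $(1,1,0,\dots,0)^T$. The product of the rows is then
\[
f(u+x_n)(v+x_n)=fuv+x_nf(u+v),
\]
where $u,v\in R_{n-1}$ are lazy vectors, $f\in R_{n-1}$ is a product of $m-2$ lazy vectors, and all are independent. If this product vanishes, then $f(u+v)=0$ and $fu^2=uf(u+v)-fuv=0$. By Lemma~\ref{lem:erase}(a) we have $\Pr[f(u+v)=0\mid f,u]\le\Pr[fv=0\mid f]$. Also, $\Pr[f=0]=\gamma(m-2,n-1)$ and $\Pr[fv=0]=\gamma(m-1,n-1)$. So it suffices to show that $\Pr[fu^2=0]\le\kappa_s$ for each fixed $f\ne0$.

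Rescale $f$ so that some monomial $x_S$ has coefficient $1$. The set $T=\{1,\dots,n-1\}\setminus S$ has $s+1$ elements. Condition on $(u_i)_{i\in S}$. For $a\in T$, let $\alpha_a$ be the coefficient of $x_Sx_a$ in $f\sum_{i\in S}u_ix_i$. For distinct $a,b\in T$, the coefficient of $x_Sx_ax_b$ in $fu^2$ is $2(u_au_b+u_a\alpha_b+u_b\alpha_a)$ plus a constant. Thus, if we put $w_a=u_a+\alpha_a$, the equation $fu^2=0$ prescribes the value of each product $w_aw_b$.

The $w_a$ are independent, with point probabilities at most $\rho$. A single product $w_aw_b$ takes its prescribed value with probability at most $\Pr[w_a=0]+\rho\Pr[w_a\ne0]\le2\rho-\rho^2$. Also, if all the products take their prescribed values, then either all $w_a$ are zero, or some nonzero $w_a$ determines the other $s$. This has probability at most $\rho^{s+1}+(s+1)\rho^s\le(s+2)\rho^s$.
\end{proof}

\begin{lemma}\label{lem:square}
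If $\max\{2\rho-\rho^2,\rho^{2/3}\}<\tau<1$, then $\gamma(n-1,n)=O_\tau(\tau^n)$.
\end{lemma}

\begin{proof}
Fix a large integer $n_0$. Call a pair $(s,n)$ \emph{admissible} if $1\le s\le n\le n_0$ and $n\ge2s-2$. Let
\[
K_s=\max\{\tau^{-n-s}\gamma(n-s,n):(s,n)\text{ is admissible}\},
\]
with $K_s=0$ if there is no such $n$. It suffices to bound $K_1$ independently of $n_0$. Choose $\sigma<1$ with $\rho<\sigma\tau^{3/2}$. Admissible pairs have $s\le n$ and $n+s\le3n/2+1$, so they satisfy $n^3\rho^n=O_\tau(\sigma^s\tau^{n+s})$.

Let $(s,n)$ be admissible. If $n\le2s$, then Lemma~\ref{lem:wide} applies to $\gamma(n-s,n)$. If $n\ge2s+1$, then Lemma~\ref{lem:column} applies, and both $(s,n-1)$ and $(s+1,n-1)$ are admissible. Together these give
\[
K_s\le\frac{\kappa_s}{\tau}K_s+K_{s+1}+C\sigma^s,
\]
with $C$ independent of $s$ and $n_0$. Since $K_s=0$ for large $s$, we deduce that
\[
K_1\le C\sum_{s\ge1}\sigma^s\cdot\prod_{s\ge1}\Big(1-\frac{\kappa_s}{\tau}\Big)^{-1}.
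\]
The product is finite because $\kappa_s\le2\rho-\rho^2<\tau$ and $\sum_s\kappa_s<\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bias}]
Take $\tau$ as in Lemma~\ref{lem:square}. Condition on the set $Z$ of columns in which the last row of $X$ is forced to be zero. Averaging over the rest of that row, we see that $\E[\psi(\per(X))\mid Z]$ is a probability. Namely, it is the probability that, in a lazy $(k-1)\times k$ matrix, every $(k-1)\times(k-1)$ submatrix using all columns of $Z$ has permanent zero. Call this probability $\gamma_z(k)$, where $z=|Z|$.

Suppose that $1\le z\le k-1$, and expose a column of $Z$. It is zero with probability $\rho^{k-1}$. Otherwise, use Lemma~\ref{lem:erase}(b) to erase all but one nonzero entry, and expand along this column. This gives $\gamma_z(k)\le\rho^{k-1}+\gamma_{z-1}(k-1)$. Iterating, and using $\rho<\tau$, we obtain
\[
\gamma_z(k)\le\frac{\rho^{k-z}}{1-\rho}+\gamma(k-z-1,k-z)=O(\tau^{k-z}).
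\]
The bound $O(\tau^{k-z})$ also holds for $z=0$, and trivially for $z=k$. Since $\E\tau^{k-|Z|}=(\eta+(1-\eta)\tau)^k$, we may take $\beta=\eta+(1-\eta)\tau$, which lies in $(1/q,1)$.

When $\eta=0$, we have $\rho=1/q$, and $\beta$ can be taken arbitrarily close to $\max\{(2q-1)/q^2,q^{-2/3}\}$. This is less than $q^{-1/2}$: for $q=3$ we have $5/9<3^{-1/2}$, and for $q\ge5$ we have $2/q<q^{-1/2}$. By continuity, we can take $\beta<q^{-1/2}$ for all sufficiently small $\eta$.
\end{proof}

\section{Proofs for general distributions}\label{sec:general}

Theorem~\ref{thm:general} follows quickly from the previous section.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
In (a), $\mu$ is a mixture in which the uniform law has weight $1-\eta_q$. So $A$ has the law of $A_{\Omega,B}$, where $\Omega$ is as in Proposition~\ref{prop:robust} with $\eta=\eta_q$, and $B$ is random. By convexity, $\TV(\Phi_A,U_n)\le\E\Delta_q(\Omega)=O(n^{-c})$.

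In (b), the hypothesis says that $\eta=\max_{\xi\ne0}|\E\psi(\xi a_{1,1})|$ is less than $1$. Let $d=\deg D$, and let $\Lambda$ be a nonzero linear functional on $\F_q[t]/(D)$. Then $\Lambda(t^j)\ne0$ for some $j<d$. So, up to an additive constant, $\Lambda(\Phi_A)=\lambda_1c_1+\dots+\lambda_kc_k$ with $\lambda_k\ne0$ and $k>n-d$. By Fact~\ref{fact:corner}, Lemma~\ref{lem:dominate} with $\eta$-lazy vectors $r_i'$, and Proposition~\ref{prop:bias}, we have $|\E\psi(\Lambda(\Phi_A))|=O(\beta^{n-d})$ with $\beta<1$. By \eqref{eq:parseval}, the distance from uniform is $O(q^{d/2}\beta^{n-d})$. This is $O(e^{-cn})$ if $d\le cn$ and $c$ is small.
\end{proof}

For the rest of the paper, $\mu$ and $A\in\Z^{n\times n}$ are as in Theorem~\ref{thm:integers}, and $e(x)=\exp(2\pi \mathrm i x)$. We need a version of the last argument for several primes.

\begin{lemma}\label{lem:level}
Let $p_1,\dots,p_r$ be fixed distinct odd primes, and suppose that $N=p_1\cdots p_r$ is coprime to the difference of some two points in the support of $\mu$. There is $\beta<1$ such that, for all monic $D_i\in\F_{p_i}[t]$ of degree at most $n/2$,
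\[
\Pr[D_i\text{ divides }\Phi_A\bmod p_i\text{ for all }i]=\prod_{i=1}^rp_i^{-\deg D_i}+O(\beta^{n/2}).
\]
\end{lemma}

\begin{proof}
By the coprimality assumption, $\eta=\max_{\xi\not\equiv0\ (N)}|\E e(\xi a_{1,1}/N)|$ is less than $1$. Let $\beta=\max_i\beta(p_i,\eta)$. It suffices to show that every nontrivial character of the group $\prod_i\F_{p_i}[t]/(D_i)$, evaluated at $\Phi_A$, has expectation $O(\beta^{n/2})$.

By the Chinese remainder theorem, this group is generated by the images of the $t^j$ with $j<n/2$. So, up to a constant factor, the character equals $e(G/N)$, where $G=\lambda_1c_1+\dots+\lambda_kc_k$ with $k>n/2$ and $\lambda_k\not\equiv0\pmod N$. Choose a prime $p\mid N$ with $p\nmid\lambda_k$. Condition on the entries outside the top-left $k\times k$ submatrix, whose rows we call $r_1,\dots,r_k$. Write $G=\xi\cdot r_1+G_0$ as in Lemma~\ref{lem:dominate}. If $r_1'\in\F_p^k$ is an independent $\eta$-lazy vector, then
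\[
|\E e(G/N)|\le\E\,\eta^{\#\{j\,:\,p\,\nmid\,\xi_j\}}=\E e(\xi\cdot r_1'/p).
\]
The polynomial $\xi\cdot r_1'$ over $\F_p$ has multilinear part $\lambda_k\per$. By Lemma~\ref{lem:dominate} and Proposition~\ref{prop:bias}, the right-hand side is $O(\beta^k)$.
\end{proof}

To use Lemma~\ref{lem:level}, we bound the event of having a divisor of degree $k$ by a combination of divisibility conditions.

\begin{lemma}\label{lem:sieve}
Let $p$ be a prime, and let $k$ be sufficiently large in terms of $p$. There are real numbers $\alpha_D$, indexed by the monic $D\in\F_p[t]$ of degree at most $2k$, such that
\[
\sum_D|\alpha_D|\le p^{2k},\qquad\sum_D\alpha_D\,p^{-\deg D}\le k^{-1/100},
\]
and such that $w_{p,k}(f)=\sum_{D\mid f}\alpha_D$ is nonnegative for all monic $f$, and is at least $1$ if $f$ has a divisor of degree $k$.
\end{lemma}

For the Galois group we use the following lemma. Let $\mathcal T_n$ be the set of reductions modulo $3$ of those irreducible monic polynomials in $\Z[t]$ of degree $n$ whose Galois group does not contain the alternating group.

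\begin{lemma}\label{lem:galois}
We have $|\mathcal T_n|=o(3^n)$.
\end{lemma}

These two lemmas are variants of arguments in \cite{BK20,BKK23}; we give short proofs in Section~\ref{sec:polynomials}. Factors of bounded degree need separate treatment. For them we use a theorem of Hunter, Kwan and Sauermann~\cite[Theorem~1.2]{HKS25}.

\begin{theorem}\label{thm:HKS}
For each $\varepsilon>0$ there is $c>0$ such that the following holds. If $X$ is an $n\times n$ matrix with independent real entries whose point probabilities are at most $1-\varepsilon$, then $\Pr[\per(X)=0]\le e^{-cn}$.
\end{theorem}

\begin{lemma}\label{lem:small}
For each fixed $K$, with probability $1-o(1)$ the polynomial $\Phi_A$ has no irreducible factor of degree at most $K$.
\end{lemma}

\begin{proof}
Let $\mu$ be supported in $[-h,h]$. Then $|c_k(A)|\le(nh)^k$, so every root of $\Phi_A$ has modulus at most $2nh$. There are only $n^{O(1)}$ monic integer polynomials of degree at most $K$ whose roots all obey this bound. It therefore suffices to show that $\Pr[\Phi_A(z)=0]\le e^{-cn}$ for every $z\in\mathbb C$, with $c>0$ depending only on $\mu$.

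Apply a $\Q$-linear map $\mathbb C\to\Q$ fixing $1$ to the equation $\Phi_A(z)=0$, and clear denominators. We obtain an equation $G=0$, where $G=\lambda_0+\lambda_1c_1+\dots+\lambda_nc_n$ has integer coefficients and $\lambda_n\ne0$. Let $X$ have independent entries distributed as $\zeta(a-a')$, where $a,a'$ have law $\mu$, $\zeta$ is uniform on $\{0,1\}$, and all three are independent. The characteristic function of such an entry is $(1+|\widehat\mu|^2)/2\ge|\widehat\mu|$. So Lemma~\ref{lem:dominate} gives
\[
\Pr[G=0]=\int_0^1\E e(xG)\,dx\le\int_0^1\E e(x\lambda_n\per(X))\,dx=\Pr[\per(X)=0].
\]
Now apply Theorem~\ref{thm:HKS}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integers}]
By Gauss's lemma, a divisor of $\Phi_A$ of degree $k$ over $\Q$ gives a divisor of degree $k$ modulo every prime.

For (a), choose $r=200$ primes as in Lemma~\ref{lem:level}, and then choose $0<\theta\le1/4$ with $N^{2\theta}\beta^{1/2}<1$. Let $K$ be a large constant. For $K<k\le\theta n$, Lemmas~\ref{lem:level} and~\ref{lem:sieve} give
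\[
\Pr[\Phi_A\text{ has a divisor of degree }k]\le\E\prod_{i=1}^{200}w_{p_i,k}(\Phi_A\bmod p_i)\le k^{-2}+O(N^{2k}\beta^{n/2}).
\]
Sum over $k$, and use Lemma~\ref{lem:small} for $k\le K$. This shows that $\Phi_A$ has an irreducible factor of degree at most $\theta n$ with probability at most $1/K+o(1)$. Since $K$ is arbitrary, (a) follows.

For (b), let $p$ be a prime dividing $H$, so that $A\bmod p$ is uniform. The proportion of monic polynomials of degree $n$ over $\F_p$ with an irreducible factor of degree at least $(1-\theta)n$ is
\[
\sum_{(1-\theta)n\le d\le n}\frac{1+o(1)}{d}\ge\theta-o(1).
\]
If $p$ is odd, we apply Theorem~\ref{thm:poly}. If $p=2$, then $\Phi_A\equiv\chi_A$, and by Fact~\ref{fact:reiner} each monic polynomial of degree $n$ occurs with probability at least $2^{-n}F(2,n)\ge2^{-n}/4$. In either case, with probability at least $\theta/4-o(1)$, the reduction $\Phi_A\bmod p$ has an irreducible factor of degree at least $(1-\theta)n$. Then so does $\Phi_A$. If the event in (a) also holds, there can be no other factor.

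For (c), let $p_1,\dots,p_{200}$ be the first $200$ odd primes, and let $N$ be their product. Put $\eta=\min_i\eta_{p_i}$ and $H_0=N/\eta$. If $H\ge H_0$, then each residue class modulo $N$ has probability at least $(1-\eta)/N$. So we can generate $A\bmod N$ by choosing $\Omega$ as in Proposition~\ref{prop:robust}, then choosing the entries outside $\Omega$, and finally filling $\Omega$ with independent uniform residues. Given the first two choices, the matrices $A\bmod p_i$ are independent. Hence the tuple $(\Phi_A\bmod p_i)_i$ is within total variation distance
\[
\sum_i\E\Delta_{p_i}(\Omega)=o(1)
\]
of a tuple of independent uniformly random monic polynomials of degree $n$.

A uniformly random monic polynomial of degree $n$ over $\F_p$ is divisible by $D$ with probability $p^{-\deg D}$ whenever $\deg D\le n$. So, for large $K$ and $K<k\le n/2$, Lemma~\ref{lem:sieve} shows that the $200$ uniform polynomials all have a divisor of degree $k$ with probability at most $k^{-2}$. The probability that this happens for some such $k$ is at most $1/K$. Together with Lemma~\ref{lem:small}, this shows that $\Phi_A$ is reducible with probability at most $1/K+o(1)$, and hence with probability $o(1)$. Finally, $\Phi_A\bmod3$ is asymptotically uniform, so by Lemma~\ref{lem:galois} it lies in $\mathcal T_n$ with probability $o(1)$.
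\end{proof}

\subsection{Divisors and Galois groups}\label{sec:polynomials}

It remains to prove Lemmas~\ref{lem:sieve} and~\ref{lem:galois}. The first is a truncated form of Erd\H os's argument for the multiplication table problem: a polynomial with a divisor of a prescribed degree tends to have unusually many small irreducible factors.

\begin{proof}[Proof of Lemma~\ref{lem:sieve}]
Write $|D|=p^{\deg D}$. Let $\mathcal P$ be the set of monic irreducibles of degree at most $\sqrt k$, and let $\omega(f)$ be the number of elements of $\mathcal P$ dividing $f$. By the prime polynomial theorem,
\[
S=\sum_{\pi\in\mathcal P}\frac1{|\pi|}=\frac12\log k+O(1).
\]
Put $\ell=\lceil1.4S\rceil$, $i=\lfloor0.2S\rfloor$ and $J=2\lceil4S\rceil$. Let $d_k(f)$ be the number of monic divisors of $f$ of degree $k$, and define
\[
w_{p,k}(f)=\binom{\omega(f)}{i}\binom{\ell}{i}^{-1}+2^\ell d_k(f)\sum_{j=0}^J\Big(-\frac12\Big)^j\binom{\omega(f)}{j}.
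\]
Since $J$ is even, the sum over $j$ is at least $2^{-\omega(f)}$, by the Bonferroni inequalities. So both terms are nonnegative. The first is at least $1$ if $\omega(f)\ge\ell$, and the second is at least $1$ if $\omega(f)\le\ell$ and $d_k(f)\ge1$.

The binomial coefficient $\binom{\omega(f)}j$ counts the products of $j$ distinct elements of $\mathcal P$ that divide $f$. Expanding in this way, we can write $w_{p,k}(f)=\sum_{D\mid f}\alpha_D$. For large $k$, all $D$ that occur have degree at most $k+J\sqrt k\le2k$, and $\sum_D|\alpha_D|\le p^{k+O(\sqrt k\log k)}\le p^{2k}$. Moreover, $\sum_D\alpha_D/|D|=\E w_{p,k}(f)$ for a uniformly random monic $f$ of degree $2k$.

The first term of $w_{p,k}(f)$ has expectation at most
\[
\frac{S^i}{i!}\binom{\ell}{i}^{-1}\le\Big(\frac{S}{\ell-i}\Big)^i\le1.2^{-i}=O(e^{-0.03S}).
\]
For the second term, let $g,h$ be independent uniformly random monic polynomials of degree $k$. Counting factorisations $f=gh$ shows that
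\[
\E\Big[d_k(f)\binom{\omega(f)}j\Big]=\E\binom{\omega(gh)}j.
\]
Each $\pi\in\mathcal P$ divides $gh$ with probability $a_\pi=2/|\pi|-1/|\pi|^2$. Any $J$ of these events are independent, since $J\sqrt k\le k$. So for $j\le J$ the last expectation is the $j$th elementary symmetric polynomial in the $a_\pi$. By the Bonferroni inequalities again, the second term has expectation at most
\[
2^\ell\Big(\prod_{\pi\in\mathcal P}\Big(1-\frac{a_\pi}2\Big)+\frac{S^{J+1}}{(J+1)!}\Big)=O(2^\ell e^{-S})=O(e^{-0.029S}),
\]
where we used $1.4\log2<0.971$. Thus $\E w_{p,k}(f)=O(k^{-0.014})$, which is at most $k^{-1/100}$ for large $k$.
\end{proof}

For the second lemma we use the following theorem of {\L}uczak and Pyber~\cite{LP93}. Call a partition of $n$ \emph{exceptional} if it is the cycle type of an element of a transitive subgroup of $S_n$ that does not contain the alternating group.

\begin{theorem}\label{thm:LP}
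The cycle type of a uniformly random element of $S_n$ is exceptional with probability $o(1)$.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:galois}]
Let $f\in\mathcal T_n$ be the reduction of $\tilde f\in\Z[t]$, as in the definition of $\mathcal T_n$. Write $f=gh$, where $h$ is the repeated part of $f$, and let $\lambda$ be the partition formed by the degrees of the irreducible factors of $g$. Each root of $g$ is the reduction of exactly one root of $\tilde f$ in $\overline{\Q}_3$. So a lift of the Frobenius automorphism permutes the roots of $\tilde f$ with cycle type $\lambda\cup\nu$, for some partition $\nu$ of $\deg h$. This cycle type is exceptional.

By \eqref{eq:repeated}, it suffices to fix $h$ and $\nu$, and to show that the number of possible $g$ is $o(3^n)$. Let $d=\deg h$. For a partition $\lambda$ of $n-d$ with $m_j$ parts equal to $j$, put $z_\lambda=\prod_jj^{m_j}m_j!$. A uniformly random element of $S_{n-d}$ has cycle type $\lambda$ with probability $1/z_\lambda$. There are at most $3^j/j$ monic irreducibles of degree $j$, so at most $3^{n-d}/z_\lambda$ squarefree monic polynomials have type $\lambda$. Thus we need to show that
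\[
\sum_{\lambda\,:\,\lambda\cup\nu\text{ is exceptional}}\frac1{z_\lambda}=o(1).
\]
Fix $M$. A random permutation has on average at most one cycle of each length, so the $\lambda$ with $m_j>M$ for some $j\le d$ contribute at most $d/M$. All other $\lambda$ satisfy $z_{\lambda\cup\nu}=O_{d,M}(z_\lambda)$, so by Theorem~\ref{thm:LP} they contribute $o(1)$. Letting $M\to\infty$ completes the proof.
\end{proof}

\end{document}
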